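\documentclass[11pt,a4paper,fleqn]{article}

\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[margin=25mm]{geometry}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\diver}{\mathop{\rm div}\nolimits}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
{\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{note}{Note}}

\begin{document}

\par\noindent{\LARGE\bf Potential systems and blow-up\\
for two-component diffusion equations\par}

{\vspace{5mm}\par\noindent\hspace*{8mm}\parbox{140mm}{\small
Potential systems are applied to the regularity problem for uniformly parabolic systems.
In every space dimension, including one and two, a scalar complex equation
$u_t=\diver(d(u)\nabla u)$ with a smooth coefficient is constructed for which a bounded
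smooth solution becomes discontinuous in finite time. This answers a question of Mooney.
The argument of $d$ can be made arbitrarily small.
Blow-up in $L^p$ is obtained for equations of the same form and any given $p>2$.
For linear equations whose coefficient lies in a sector of half-angle $\theta$,
blow-up in $L^p$ is shown to be possible exactly when $p>2/(1-\cos\theta)$.
}\par\vspace{5mm}}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

The subject of this paper is the class of quasilinear diffusion systems
\begin{equation}\label{sys}
u_t=\diver(\mathcal A(u)\nabla u),\qquad x\in\R^n,\quad u\in\R^m,
\end{equation}
which model mixtures and interacting populations (see e.g.~\cite{Amann,Jungel}).
The coefficient $\mathcal A(u)$ is a linear operator on $m\times n$ matrices that depends smoothly on~$u$.
We assume uniform parabolicity: $\mathcal A$ is bounded and $\mathcal AP\cdot P\ge c|P|^2$ with $c>0$.
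A small subclass with $m=2$ consists of the scalar complex equations
\begin{equation}\label{qeq}
u_t=\diver(d(u)\nabla u),\qquad u\in\C,
\end{equation}
where $d$ is a bounded complex function and $\Re d\ge c$.
Along with them we study the linear equations
\begin{equation}\label{leq}
u_t=\diver(a(t,x)\nabla u),\qquad u\in\C,
\end{equation}
under the same assumptions on the values of~$a$.

The regularity problem asks for which $n$ and $m$ the weak solutions of~\eqref{sys} must be continuous.
For $m=1$ they are, by the theorem of J.~Nash~\cite{Nash}.
For systems they are continuous outside a small closed set~\cite{GiaquintaStruwe}.
Following the elliptic examples of E.~De~Giorgi~\cite{DeGiorgi} and of E.~Giusti and M.~Miranda~\cite{GiustiMiranda},
J.~Star\'a, O.~John and J.~Mal\'y~\cite{SJM,SJ} found solutions with $m=n\ge3$ which start smoothly
and become discontinuous.
C.~Mooney~\cite{Mooney1} did this for $n=2$ and $m=4$.
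Singular solutions of linear complex equations with matrix coefficients were constructed by
J.~Frehse and J.~Meinel~\cite{FrehseMeinel} for $n\ge3$ and by Mooney~\cite{Mooney2} for $n\ge2$.
In~\cite{Mooney2} it is remarked that the planar quasilinear example can be reduced to $m=3$, and
\emph{the case $n=m=2$, in particular the scalar complex case, is posed as an open problem}.
The difficulty is that the coefficients must be a single-valued function of~$u$,
and a two-dimensional target leaves little room for this.
None of the examples above covers $n=1$, for any~$m$.
We know of no later work that settles these cases,
but we have not been able to check this against the most recent literature.

Our method is taken from group analysis.
G.~Bluman, G.~Reid and S.~Kumei~\cite{BRK} proposed to study an equation in conserved form through its potential system.
I.G.~Lisle~\cite{Lisle} and R.O.~Popovych and N.M.~Ivanova~\cite{PI} showed that for real diffusion equations
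the potential and the space variable play equal roles in this system.
Its equivalence group acts linearly on them, acts projectively on~$u$, and contains the hodograph
transformation which interchanges them.
In~\cite{PI} this idea is used to classify potential symmetries and to transform invariant solutions.
We use the potential system with a complex potential. Parabolicity then becomes a pointwise inequality,
and for invariant solutions written in a scaling-invariant variable it becomes an elementary condition on a plane curve.

In this way we solve the regularity problem in all the remaining cases.
For every $n\ge1$ there is an equation~\eqref{qeq} with a bounded solution which
forms a discontinuity at a single point (Theorem~\ref{Tbounded}).
So continuity holds throughout class~\eqref{sys} only for $m=1$.
We also find the exact range of $p$ in which solutions of~\eqref{leq} stay in $L^p$ when $\arg a$ is restricted
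(Theorem~\ref{Tsharp}), and we show that no $L^p$ bound with $p>2$ holds throughout class~\eqref{qeq} (Theorem~\ref{Tunbounded}).
The proofs do not depend on the papers cited.

The material is arranged as follows.
Section~2 fixes the notation and recalls what is known.
In Section~3 the construction of singular solutions is reduced to the choice of a curve.
A slowly turning curve is analyzed in Section~4 and gives the first two theorems,
together with a corollary on cross-diffusion systems with an entropy.
A quickly traversed curve gives the third theorem in Section~5.

\section{Known results on regularity}

The earlier results closest to ours are collected in Table~1.
In Cases~4--6 the equation is linear, the unknown is a complex scalar, and the coefficient is a complex $n\times n$ matrix.

\begin{center}
{\bf Table~1.} Regularity for uniformly parabolic equations and systems\\[1ex]
\footnotesize\renewcommand{\arraystretch}{1.2}
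\begin{tabular}{|l|l|l|l|l|}
\hline
N & Coefficients & Dimensions & Result & Source\\
\hline
1 & real, measurable & $m=1$, $n\ge1$ & H\"older continuity & \cite{Nash}\\
2 & $\mathcal A(u)$ & $m=n\ge3$ & discontinuity in finite time & \cite{SJM,SJ}\\
3 & $\mathcal A(u)$ & $m=4$, $n=2$ & discontinuity in finite time & \cite{Mooney1}\\
4 & complex, independent of $t$ & $n\le2$ & Gaussian bounds for the heat kernel & \cite{AMT}\\
5 & complex & $n\ge3$ & singular solutions & \cite{FrehseMeinel}\\
6 & complex & $n\ge2$ & blow-up in $L^p$ for any given $p>2$ & \cite{Mooney2}\\
\hline
\end{tabular}
\end{center}

Throughout, ``smooth'' means $C^\infty$ up to the boundary, $B$ is the closed unit ball of $\R^n$, and
\[
\Pi=\big((-\infty,0]\times\R^n\big)\setminus\{(0,0)\},\qquad
Q=\big([-1,0]\times B\big)\setminus\{(0,0)\}.
\]
A solution which is smooth on $Q$ thus has smooth initial and boundary values, and it can be singular only at the origin.

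\begin{definition}
For $0<\theta\le\pi/2$ let $S_\theta=\{a\in\C\setminus\{0\}\colon|\arg a|<\theta\}$.
A coefficient is called \emph{$\theta$-admissible} if its values lie in a compact subset of~$S_\theta$.
\end{definition}

An equation with a $\theta$-admissible coefficient is uniformly parabolic.
The next statement is a special case of the $L^p$-dissipativity criterion of A.~Cialdea and V.~Maz'ya~\cite{CM}
(see also~\cite{CD}). We include its short proof.

\begin{lemma}\label{Lp}
Let $0<\theta<\pi/2$ and $2\le p\le p_\theta:=2/(1-\cos\theta)$.
Suppose that $a$ and $u$ are smooth on~$Q$ and satisfy~\eqref{leq}, and that $a$ is $\theta$-admissible.
Then $\|u(t,\cdot)\|_{L^p(B)}$ is bounded for $-1\le t<0$.
\end{lemma}

\begin{proof}
Integration by parts gives
\[
\frac1p\frac{d}{dt}\int_B|u|^p=\Re\int_{\p B}a|u|^{p-2}\bar u\,x\cdot\nabla u
-\sum_j\int_B\Re\big(a\,\p_ju\,\p_j(|u|^{p-2}\bar u)\big).
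\]
The boundary term is bounded. Where $u\ne0$, write $\bar u\,\p_ju/|u|=w_1+iw_2$. Then
\[
\p_ju\,\p_j(|u|^{p-2}\bar u)=|u|^{p-2}\big((p-1)w_1^2+w_2^2+i(p-2)w_1w_2\big).
\]
The modulus of the argument of this number is at most
$\arctan\frac{p-2}{2\sqrt{p-1}}=\arcsin(1-2/p)\le\pi/2-\theta$.
Where $u=0$, the left-hand side is real and nonnegative.
Hence all the integrands in the sum are nonnegative.
\end{proof}

\section{Invariant solutions of the potential system}

Let $u$ and $a$ depend only on $t$ and $r=|x|$. In the variable $z=r^n/n$ equation~\eqref{leq} has conserved form,
and its potential system is
\begin{equation}\label{pot}
v_z=u,\qquad v_t=r^{2n-2}a\,u_z.
\end{equation}
For $n=1$ and real $a=d(u)$ this is the system of~\cite{PI} without convection.
We read~\eqref{pot} as a definition of $u$ and $a$ in terms of the potential~$v$.

Fix a complex number
\[
\gamma=\alpha+i\omega\ne0,\qquad -\tfrac12<\alpha\le0.
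\]
The class of systems~\eqref{pot} admits the equivalence transformations
\[
\tilde t=\lambda^2t,\quad \tilde z=\lambda^nz,\quad \tilde v=\lambda^{n(1+\gamma)}v,\quad
\tilde u=\lambda^{n\gamma}u,\quad \tilde a=a\qquad(\lambda>0).
\]
With $\tau=\sqrt{-t}$ and $\xi=r/\tau$, the triples invariant under them are
$v=\tau^{n(1+\gamma)}V(\xi)$, $u=\tau^{n\gamma}U(\xi)$, $a=A(\xi)$.
For such triples~\eqref{pot} reduces to
\begin{equation}\label{red}
V'=\xi^{n-1}U,\qquad 2A\,\xi^{n-1}U'=\xi^nU-n(1+\gamma)V.
\end{equation}

The ratio $v/(zu)$ is a scaling invariant.
(It equals $\hat z\hat u/\hat v$ under the hodograph transformation of~\cite{PI}, $\hat z=v$, $\hat v=z$, $\hat u=1/u$,
which for complex $v$ does not give a new real independent variable.)
We take this invariant as the free function, in the normalization
\[
(1+\gamma)\frac{v}{zu}=1+\gamma-\gamma X.
\]
System~\eqref{red} is then solved by one quadrature. We use the variables
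\[
\sigma=n\ln\xi,\qquad \rho=(r^2-t)^{1/2},\qquad s=\frac{\xi^2}{1+\xi^2}=\frac{r^2}{\rho^2},
\]
and a dot denotes $d/d\sigma$. The functions $\rho$ and $s$ are smooth on~$\Pi$, and $0\le s\le1$.

\begin{definition}\label{Dprofile}
A smooth function $X\colon\R\to\C$ of the variable $\sigma$ is called a \emph{profile} if

(i) $X=E\xi^2$ for small $\xi$ and $X=1+C\xi^{-2}$ for large $\xi$, where $E\in\C\setminus\{0\}$ and $C>0$;

(ii) the functions $X-1$, $X+\dot X$ and $N=1+\gamma-\gamma X$ have no zeros.

\noindent
With a profile we associate the functions
\begin{equation}\label{gA}
g=\frac{X+\dot X}{N},\qquad A=\frac{\xi^2(X-1)}{2ng},\qquad
\zeta=\int_{-\infty}^\sigma g\,d\sigma,\qquad U=e^{\gamma\zeta}.
\end{equation}
\end{definition}

\begin{lemma}\label{Lsol}
For any profile, $g/s$ and $A$ extend to smooth nonvanishing functions of $s\in[0,1]$, and
\begin{equation}\label{ends}
A|_{s=0}=-\frac{1+\gamma}{2(n+2)E},\qquad A|_{s=1}=\frac C{2n}.
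\end{equation}
Moreover,
\begin{equation}\label{sol}
u=\tau^{n\gamma}U=\rho^{n\gamma}F(s),
\end{equation}
where $F$ is smooth and has no zeros on $[0,1]$.
The functions $u$ and $a=A$ are smooth on~$\Pi$ and satisfy~\eqref{leq} there.
\end{lemma}

\begin{proof}
For small and for large $\xi$ we have, respectively,
\begin{equation}\label{gends}
g=\frac{(1+2/n)E\xi^2}{1+\gamma-\gamma E\xi^2},\qquad
g=\frac{1+(1-2/n)C\xi^{-2}}{1-\gamma C\xi^{-2}}.
\end{equation}
Together with~(ii), this gives the statements on $g/s$ and~$A$.
It also shows that $\zeta$ is a smooth function of $\xi^2$ near $s=0$ and that
$\zeta-\sigma$ is a smooth function of $\xi^{-2}$ near $s=1$, since
\[
\frac{d\zeta}{d(\xi^2)}=\frac{ng}{2\xi^2},\qquad
\frac{d(\zeta-\sigma)}{d(\xi^{-2})}=-\frac n2\,\xi^2(g-1).
\]
As $\sigma=\frac n2\ln\frac s{1-s}$, the function $\zeta+\frac n2\ln(1-s)$ is smooth on $[0,1]$.
In view of $\tau^2=\rho^2(1-s)$, formula~\eqref{sol} holds with
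$F=\exp\big(\gamma\zeta+\frac{n\gamma}2\ln(1-s)\big)$.

Now put $V=\xi^nUN/(n(1+\gamma))$. Using $\xi^n=e^\sigma$, $\dot U=\gamma gU$ and $\dot N=-\gamma\dot X$, we obtain
\begin{gather*}
\dot V=\frac{\xi^nU}{n(1+\gamma)}\big(N+\gamma(X+\dot X)-\gamma\dot X\big)=\frac{\xi^nU}{n},\\
2A\,\xi^{n-1}U'=2n\gamma\,\xi^{n-2}AgU=\gamma(X-1)\xi^nU=(1-N)\xi^nU.
\end{gather*}
These are equations~\eqref{red}. So~\eqref{pot}, and hence~\eqref{leq}, holds for $t<0$, $x\ne0$.
By continuity~\eqref{leq} holds on all of~$\Pi$.
\end{proof}

\begin{note}\label{Nsize}
By~\eqref{sol}, $|u|$ lies between two positive multiples of $\rho^{n\alpha}$,
and the space derivatives of $u$ of order $j$ are $O(\rho^{n\alpha-j})$.
Since $\alpha>-1/2$, we have $u\in L^\infty(-1,0;L^2(B))$ and $\nabla u\in L^2(Q)$.
Thus $u$ is a weak solution in the usual energy class.
If $\alpha=-1/q$ and $p>q$, then integration over $|x|<\tau$ gives
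\begin{equation}\label{blow}
\|u(t,\cdot)\|_{L^p(B)}^p\ge c\,\tau^{n(1-p/q)}\to\infty\quad\mbox{as}\quad t\to0-.
\end{equation}
\end{note}

To pass from~\eqref{leq} to~\eqref{qeq} we have to recover $s$ from the value of~$u$.

\begin{lemma}\label{Lquasi}
Suppose that a profile satisfies $A\in S_\theta$ for all $s\in[0,1]$ and
\begin{equation}\label{mono}
\omega>0,\qquad \Im\frac E{1+\gamma}>0,\qquad \Im g>0\quad\mbox{for all }\sigma\in\R.
\end{equation}
Put $Y=\int_\R\Im g\,d\sigma$.

{\rm(a)} If $\alpha=0$, then $s$ is a smooth function of $|u|\in[e^{-\omega Y},1]$, and $a=d(u)$ on~$\Pi$
for a smooth $\theta$-admissible function $d$ which depends only on $|u|$ and equals~$1$ outside an annulus.

{\rm(b)} If $\alpha<0$ and $Y<\Lambda:=2\pi|\alpha|/|\gamma|^2$, then $a=d(u)$ on~$Q$
for a smooth $\theta$-admissible function $d$ on $\C$ with bounded derivatives of all orders.
\end{lemma}

\begin{proof}
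The function $y=\Im\zeta$ is smooth in $s\in[0,1]$ by the proof of Lemma~\ref{Lsol}, and
\[
\frac{dy}{ds}=\frac{n\Im g}{2s(1-s)}>0\quad\mbox{for}\quad 0<s<1.
\]
By~\eqref{gends}, the values of this derivative at $s=0$ and $s=1$ are $\frac{n+2}2\Im\frac E{1+\gamma}$ and $\frac n2C\omega$.
Both are positive. So $y$ is a diffeomorphism of $[0,1]$ onto $[0,Y]$, and $A=b(y)$ with $b$ smooth on $[0,Y]$.
The sector $S_\theta$ is open and convex and contains~$1$.
Hence $b$ has a smooth $\theta$-admissible extension to $\R$
which equals~$1$ outside any prescribed neighborhood of $[0,Y]$.

Recall that $u=\exp\big(\gamma(n\ln\tau+\zeta)\big)$.
In case~(a) this gives $|u|=e^{-\omega y}$, and we take $d(u)=b(-\omega^{-1}\ln|u|)$, $d(0)=1$.

In case~(b) we extend $b$ from $[0,Y]$ to a smooth $\theta$-admissible function of period~$\Lambda$ instead,
which is possible since $Y<\Lambda$.
A change of the branch of $\ln u$ changes $\Im(\gamma^{-1}\ln u)$ by a multiple of~$\Lambda$.
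Therefore $d_0(u)=b(\Im(\gamma^{-1}\ln u))$ is a smooth single-valued function on $\C\setminus\{0\}$, and $a=d_0(u)$.
Its derivatives of order $j$ are $O(|u|^{-j})$.
On $Q$ we have $|u|\ge c>0$ by Note~\ref{Nsize}.
It remains to put $d=\chi d_0+1-\chi$, where $\chi\colon\C\to[0,1]$ is smooth, vanishes near~$0$ and equals~$1$ for $|u|\ge c$.
\end{proof}

\begin{note}
Choosing the solution first and then writing the coefficients as functions of it is the strategy
of~\cite{GiustiMiranda,SJ,Mooney1}.
Self-similar solutions which rotate in the target were used in~\cite{Mooney1,Mooney2}.
What we add is the parametrization~\eqref{gA} through the potential system and the profiles found below.
\end{note}

\section{Analysis of slowly turning profiles}

Fix a smooth function $\beta\colon[0,1]\to[0,\pi]$ which equals $\pi$ near~$0$ and vanishes near~$1$.
For $R>1$ and $L>0$ we define a smooth curve $X$ which goes from $0$ to $-R$ along the real axis,
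then to $R$ along the upper semicircle, and then to $1$ along the real axis.

\begin{enumerate}
\item For $\sigma\le0$, $X$ is negative and nonincreasing, $X=-\xi^2$ for small $\xi$, and $X=-R$ near $\sigma=0$.
\item For $0\le\sigma\le L$, $X=Re^{i\beta(\sigma/L)}$.
\item For $\sigma\ge L$, $X=1+W$, where $\dot W=-kW$ and $W(L)=R-1$.
The smooth function $k(\sigma)$ vanishes near~$L$, rises monotonically to~$1$, and keeps this value until $W<1/2$.
It then passes monotonically to~$2/n$ and stays equal to $2/n$.
\end{enumerate}

Condition~(i) of Definition~\ref{Dprofile} holds with $E=-1$, and $X\ne0,1$, $|X|\le R$.
Put $\mu=1+\dot X/X$. On the first piece $\mu\ge1$.
On the third piece $\mu>0$, because $X+\dot X=1+(1-k)W\ge1/2$.
On the second piece $\mu=1+i\beta'/L$, which tends to~$1$ uniformly as $L\to\infty$.
So $X$ is a profile whenever $N\ne0$, and formulas~\eqref{gA} become
\begin{equation}\label{slow}
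g=\mu\,\frac XN,\qquad A=\frac{\xi^2}{2n\mu}\Big(1-\frac1X\Big)N.
\end{equation}
The factor $1-1/X$ is positive on the first and third pieces.

Consider first $\gamma=i\omega$ with $\omega>0$, so that $N=1+i\omega(1-X)$.
Given $\theta$, choose $R$ and then $\omega$ so that
\[
1/R<\sin(\theta/3),\qquad \omega(1+R)<\sin(\theta/3).
\]
Then $1-1/X$ and $N$ belong to $S_{\theta/3}$ on the whole curve, and so does $\mu$ if $L$ is large.
By~\eqref{slow} and~\eqref{ends}, $A\in S_\theta$ for all $s\in[0,1]$.

Let us verify~\eqref{mono}. We have $\Im(E/(1+\gamma))=\omega/(1+\omega^2)>0$.
Write $X=|X|e^{i\psi}$ with $0\le\psi\le\pi$. At each point of the curve either $\psi=\pi$ or $|X|>1$. Therefore
\[
\Im\frac NX=\Im\Big(\frac{1+i\omega}X-i\omega\Big)=\frac{\omega\cos\psi-\sin\psi}{|X|}-\omega<0,
\]
i.e. $\Im(X/N)>0$. This gives $\Im g>0$ on the first and third pieces, where $\mu>0$.
The values of $X/N$ on the semicircle form a compact subset of the open upper half-plane which does not depend on~$L$.
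So $\Im g>0$ on the second piece too, if $L$ is large.

Lemma~\ref{Lsol}, Note~\ref{Nsize} and Lemma~\ref{Lquasi}(a) now apply.
Since $U$ is not constant, we have proved our main result.

\begin{theorem}\label{Tbounded}
Let $n\ge1$ and $0<\theta\le\pi/2$.
There is a smooth $\theta$-admissible function $d$, depending only on $|u|$ and equal to~$1$ outside an annulus,
for which equation~\eqref{qeq} has a bounded radial solution $u$ with the following properties.
It is smooth on~$\Pi$, and for each $t<0$ all its space derivatives are bounded on~$\R^n$. However,
\[
\sup_x|\nabla u(t,x)|=c\,(-t)^{-1/2},\qquad u(0,x)=c_0\,|x|^{in\omega}
\]
with $c>0$, $\omega>0$ and $c_0\ne0$. In particular, $u$ is discontinuous at the origin.
\end{theorem}

The case $n=2$ answers the question from~\cite{Mooney2} in the negative.

Consider next the same curve for real $\gamma$. Let $0<\theta<\pi/2$ and $p>p_\theta$. We take
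\[
p_\theta<q<p,\qquad \gamma=-1/q,\qquad R=\sqrt{q-1}.
\]
Here $R>1$, since $p_\theta>2$.
The function $N=(R^2+X)/q$ has no zeros, and it is positive on the first and third pieces.
So $A>0$ on these pieces, and also at $s=0$ and $s=1$. On the semicircle
\[
\Big(1-\frac1X\Big)N=\frac1q\Big(q-2+X-\frac{R^2}X\Big)=\frac{q-2+2i\sqrt{q-1}\,\sin\beta}{q}.
\]
As $(q-2)^2+4(q-1)=q^2$, the cosine of the argument of this number is at least $1-2/q>\cos\theta$.
Hence $A$ is $\theta$-admissible for large~$L$, and the solution from Lemma~\ref{Lsol} satisfies~\eqref{blow}.
Combined with Lemma~\ref{Lp}, this gives a sharp criterion.

\begin{theorem}\label{Tsharp}
Let $n\ge1$, $0<\theta<\pi/2$ and $2\le p<\infty$.
A $\theta$-admissible coefficient $a$ and a solution $u$ of~\eqref{leq}, both smooth on~$Q$, such that
$\|u(t,\cdot)\|_{L^p(B)}\to\infty$ as $t\to0-$, exist if and only if
\[
p>\frac2{1-\cos\theta}.
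\]
\end{theorem}

\begin{note}
Since $p_\theta\to2$ as $\theta\to\pi/2$, Theorem~\ref{Tsharp} extends Case~6 of Table~1 to $n=1$ and to scalar coefficients.
By Case~4, the dependence of $a$ on $t$ is essential for $n\le2$.
In both theorems only the argument of the coefficient is prescribed.
The ratio $\sup|a|/\inf|a|$ is finite, but it grows with~$L$.
\end{note}

Written as a real system, \eqref{qeq} has a nonsymmetric diffusion matrix.
Equivalence transformations allow us to transfer Theorem~\ref{Tbounded} to systems with a symmetric mobility
and an arbitrary entropy.

\begin{corollary}\label{Centropy}
Let $n\ge1$ and $m\ge2$. On an open subset of $\R^m$, let $h$ be a smooth function with positive definite Hessian
and let $M_0$ be a smooth symmetric positive definite matrix function.
Let $O$ be an open ball in this set.
Then there is a smooth symmetric positive definite $M$, equal to $M_0$ outside~$O$, such that the system
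\[
w_t=\diver\big(M(w)\nabla h'(w)\big)
\]
has a solution which is smooth on~$\Pi$, takes values in a compact subset of~$O$, and is discontinuous at the origin.
\end{corollary}

\begin{proof}
The transformations $w=w_0+P\tilde w$, $\tilde h=h$, $\tilde M=P^{-1}M(P^{-1})^{\rm T}$ preserve the class.
So we may assume that $O$ is centered at~$0$ and $h''(0)=I$.
Identify $\C$ with a coordinate plane in~$\R^m$ and put $w=\delta u$,
where $u$ is the solution from Theorem~\ref{Tbounded} and $\delta>0$ is small.

For $x\ne0$ we have $\p_ju=in\omega\,gu\,x_j/r^2$. This is a real multiple of the unit vector $e=igu/|gu|$.
By Lemmas~\ref{Lsol} and~\ref{Lquasi}(a), $e$ is a smooth function of $u$ on the annulus $K=\{\exp(-\omega Y)\le|u|\le1\}$.
Consider the vectors $f=d(u)e$ (a complex product) and $l=h''(\delta u)e$.
As $\delta\to0$, the scalar product $f\cdot l$ tends to $\Re d(u)$ uniformly on~$K$.
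Fix $\delta$ so that $f\cdot l>0$ and $\delta K\subset O$. The matrix
\[
M_1=\frac{ff^{\rm T}}{f\cdot l}+I-\frac{l\,l^{\rm T}}{|l|^2}
\]
is smooth on $\delta K$, symmetric and positive definite, and $M_1l=f$.
Hence $M_1\p_j(h'(w))=\delta\,d(u)\p_ju$.
Extend $M_1$ to a neighborhood of $\delta K$ in $O$, keeping it symmetric and positive definite,
and join it to $M_0$ by a convex combination with a cut-off function.
\end{proof}

\begin{note}
For $h=|w|^2/2$ and $M_0=I$ we get a system~\eqref{sys} with symmetric coefficients for every $n\ge1$ and $m\ge2$.
One may also take for $h$ the Boltzmann entropy on a simplex, as in~\cite{Jungel}.
Thus boundedness and an entropy structure do not imply continuity, even for two components on a line.
\end{note}

\section{Unbounded solutions of quasilinear equations}

For $\alpha<0$, Lemma~\ref{Lquasi} requires the additional bound $Y<\Lambda$.
To meet it we use a curve which is traversed quickly.
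Let $p>2$, fix $q\in(2,p)$, and take $\gamma=-1/q+i\omega$ with a small $\omega>0$.
Then $\Lambda=2\pi q/(1+q^2\omega^2)$. In terms of $W=X-1$ we have $N=1-\gamma W$,
and the inequalities $\Im g>0$, $\Re A>0$ read
\begin{equation}\label{cone}
\Im g>0,\qquad \Re\frac gW>0,\qquad\mbox{where}\quad g=\frac{\dot W+W+1}{N}.
\end{equation}
Since $\Im(1/\gamma)<0$, we have $N\ne0$ whenever $\Im W\ge0$.

\begin{lemma}\label{Lcurve}
For all sufficiently small $\omega>0$ there is a continuous curve $\Gamma(\varphi)$, $0\le\varphi\le\varphi_2$,
made of two smooth arcs, which joins $-1$ to a positive number within $\{\Im W\ge0\}\setminus\{0\}$
and for which $G=\Gamma'/(1-\gamma\Gamma)$ satisfies
\[
\Im G>0,\qquad \Re\frac G\Gamma>0\quad\mbox{on both closed arcs},\qquad
\int_0^{\varphi_2}\Im G\,d\varphi<\pi q.
\]
\end{lemma}

\begin{proof}
Choose $\kappa>0$ with $(q-1)e^{-\kappa\pi}>1$ and define the first arc by
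\[
1/\Gamma=\gamma-(1+\gamma)e^{(i-\kappa)\varphi}.
\]
Then $\Gamma(0)=-1$ and $G=(\kappa-i)\Gamma$.
For $\omega=0$ we have $q/\Gamma=-1-(q-1)e^{(i-\kappa)\varphi}$,
so there is $\varphi_*\in(0,\pi)$ with $\Re\Gamma(\varphi_*)>0$. Still for $\omega=0$, on $[0,\varphi_*]$
\[
\frac1\varphi\Im\frac1\Gamma<0,\qquad \int_0^\varphi\Im G\,d\varphi<\pi q.
\]
The first expression is extended to $\varphi=0$ by continuity, and the integral equals $q\arg(1+\Gamma/q)$.
Both expressions are jointly continuous in $(\varphi,\omega)$,
so all three inequalities persist for small $\omega>0$.
We stop the first arc at the first zero $\varphi_1\in(0,\varphi_*)$ of $\Re\Gamma$.
It lies in the closed second quadrant and ends on the positive imaginary axis.
On it $\Im G=\kappa\Im\Gamma-\Re\Gamma>0$ and $\Re(G/\Gamma)=\kappa>0$.

Now fix $\omega$ and take $\varepsilon\in(0,\pi/2)$ so small that $\nu=\Im(\gamma e^{i\varepsilon})>0$.
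Continue the curve by the solution of $\Gamma'=e^{i\varepsilon}(1-\gamma\Gamma)$, so that $G=e^{i\varepsilon}$.
At a point $\Gamma=i\eta$ with $\eta\ge0$ we have $\Re\Gamma'=\cos\varepsilon+\nu\eta>0$.
Hence $\Re\Gamma>0$ for $\varphi>\varphi_1$ as long as $\Im\Gamma\ge0$.
The argument of $\Gamma-1/\gamma$ decreases at the constant rate~$\nu$, and it belongs to $(0,\pi)$ while $\Im\Gamma\ge0$.
So the curve reaches the positive real axis at a first moment $\varphi_2\le\varphi_1+\pi/\nu$.
On this arc $\Im G=\sin\varepsilon>0$ and $|\arg(G/\Gamma)|=|\varepsilon-\arg\Gamma|<\pi/2$.
Its contribution to the integral is at most $\pi\nu^{-1}\sin\varepsilon$, which tends to zero with~$\varepsilon$.
\end{proof}

Fix $\omega>0$ for which Lemma~\ref{Lcurve} holds and $\pi q+2nq\omega<\Lambda$.
We define a continuous function $W(\sigma)$ in three pieces.

\emph{The initial piece.}
For a small $\varphi_0>0$ put $E=1+\Gamma(\varphi_0)$ and $W=-1+E\xi^2$ for $\sigma\le0$.
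As $\varphi_0\to0$, we have $E/\varphi_0\to(1+\gamma)G(0)$ and, uniformly in $\sigma\le0$,
\[
W\to-1=\Gamma(0),\qquad \frac g{\varphi_0\xi^2}\to\Big(1+\frac2n\Big)G(0).
\]
So for small $\varphi_0$ inequalities~\eqref{cone} hold on this piece, $\Im(E/(1+\gamma))>0$, and $\Re A|_{s=0}>0$.
The contribution of the piece to $Y$ is $O(\varphi_0)$.

\emph{The middle piece.}
Put $W=\Gamma(\varphi_0+\ell\sigma)$ for $0\le\sigma\le(\varphi_2-\varphi_0)/\ell$.
Then $g=\ell G+(1+W)/N$, where the second term is bounded independently of~$\ell$.
For large $\ell$ inequalities~\eqref{cone} hold, and the contribution to $Y$ is at most $\pi q+O(1/\ell)$.

\emph{The final piece.}
Starting from $\Gamma(\varphi_2)>0$, solve $\dot W=-kW$.
Here $k(\sigma)$ is smooth, equals~$1$ until $W<1/2$, then passes monotonically to $2/n$ and stays there.
Thus $k\ge1/n$ and $\dot W+W+1\in[1/2,3/2]$.
Since $W>0$ and $N=1+W/q-i\omega W$, inequalities~\eqref{cone} hold. The contribution to $Y$ is
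\[
\int(\dot W+W+1)\frac{\omega W}{|N|^2}\,d\sigma\le\frac32\,n\omega\int_0^\infty\frac{dW}{(1+W/q)^2}=\frac32\,nq\omega.
\]

Taking $\varphi_0$ small and then $\ell$ large, we get $Y<\pi q+2nq\omega<\Lambda$.

It remains to remove the three corners of~$W$.
At a corner $\sigma_0$, inequalities~\eqref{cone} define an open convex set of values of $\dot W$.
This set contains both one-sided derivatives and hence the segment $J$ between them.
Replace $W$ by $W+\chi\,(\eta_\delta*W-W)$, where $\eta_\delta$ is a standard mollifier and
$\chi\colon\R\to[0,1]$ is a cut-off function equal to~$1$ near~$\sigma_0$.
Choose the support of $\chi$ short and then $\delta$ small.
On this support the new pair $(W,\dot W)$ is then as close as we wish to $\{W(\sigma_0)\}\times J$.
So~\eqref{cone} and the conditions $W\ne0$, $N\ne0$, $Y<\Lambda$ are preserved.

The function $X=1+W$ is now a profile to which Lemma~\ref{Lquasi}(b) applies with $\theta=\pi/2$.
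By Note~\ref{Nsize} we arrive at the following statement.

\begin{theorem}\label{Tunbounded}
For any $n\ge1$ and $p>2$ there is a smooth function $d\colon\C\to\C$, bounded together with all its derivatives
and satisfying $\inf\Re d>0$, for which equation~\eqref{qeq} has a solution that is smooth on~$Q$,
belongs to the energy class, and satisfies $\|u(t,\cdot)\|_{L^p(B)}\to\infty$ as $t\to0-$.
\end{theorem}

\section{Conclusion}

We have shown that Nash's continuity theorem does not extend to class~\eqref{sys} for any $n\ge1$ and $m\ge2$.
It already fails for one complex equation on a line whose coefficient depends only on $|u|$ and has arbitrarily small argument.
For linear equations the dissipativity exponent $p_\theta$ is the exact limit of $L^p$ bounds.

Several questions remain.
Is $p_\theta$ also the exact threshold in the quasilinear class~\eqref{qeq}?
Our solutions are defined on the whole space or have smooth Dirichlet data.
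Does the same singularity occur under periodic or no-flux boundary conditions, and is it stable?
The mobility in Corollary~\ref{Centropy} is adapted to the solution.
Can a profile be found for one of the cross-diffusion models used in applications?

\end{document}
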